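\documentclass[oneside,10pt,DIV=16,titlepage=false]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\title{Stationary harmonic maps:\\ $W^{2,1}$-estimates for general targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider stationary harmonic maps $u:B_2\subset\R^n\to\cN$, where $\cN$ is an arbitrary closed manifold. For every $k$ we bound
\[
 \int_{B_1}|\nabla^k u|^{2/k}
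\]
in terms of the Dirichlet energy, with no smallness assumption. The case $k=2$ proves Rivi\`ere's $W^{2,1}$-conjecture for stationary maps in all dimensions. The same argument gives a uniform $W^{1,1}$-estimate for stationary half-harmonic maps.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $\cN\subset\R^\ell$ be a smooth closed submanifold and let $n\ge2$. We study critical points of the Dirichlet energy
\[
 \mathcal D(u)=\int_{B_2}|\nabla u|^2,\qquad u\in\cN\ \text{ a.e. in }B_2\subset\R^n .
\]
Such a weakly harmonic map is called \emph{stationary} if in addition
\begin{equation}\label{eq:stat}
 \int |\nabla u|^2\dv X-2\,\partial_ju\cdot\partial_lu\ \partial_jX^l=0\qquad\text{for all }X\in C_c^\infty(B_2,\R^n).
\end{equation}
Smooth harmonic maps and energy minimizers are stationary.

The Euler--Lagrange equation places $\Delta u$ in $L^1$, which by itself does not bound $\nabla^2u$ in $L^1$. If $\cN$ is a round sphere, a compensation phenomenon supplies the bound. In that case
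\[
 \Delta u^j=\sum_l(u^l\nabla u^j-u^j\nabla u^l)\cdot\nabla u^l,\qquad \dv(u^l\nabla u^j-u^j\nabla u^l)=0,
\]
so $\Delta u$ belongs to a Hardy space \cite{CLMS,Hel}. Lin and Rivi\`ere \cite{LinRiv} derived the energy identity for sphere-valued stationary maps from the resulting $W^{2,1}$-estimate. For a general target the equation still has an antisymmetric structure, but the associated change of gauge requires small energy. Rivi\`ere \cite{Riv} conjectured that the energy of a harmonic map nevertheless controls $\int_{B_1}|\nabla^2u|$, for every $n$ and every $\cN$.

For $n=2$ the conjecture was proved by Lamm and Sharp \cite{LS}; see also Laurain and Rivi\`ere \cite{LauRiv}. For $n\ge3$, stronger estimates hold when the energy cannot concentrate, that is, for minimizers and for targets without harmonic two-spheres \cite{Lin,CN,NV17}. In general, $\varepsilon$-regularity and a covering argument bound $\nabla^2u$ in weak $L^1$. Naber and Valtorta \cite{NV24} proved the energy identity for all targets by an argument that avoids the $W^{2,1}$-estimate. To our knowledge the estimate itself has remained open for $n\ge3$, even for smooth maps. We prove it, together with its analogues of all orders.

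\begin{theorem}\label{th:H}
Let $u\in W^{1,2}(B_2,\cN)$ be a stationary harmonic map with $\int_{B_2}|\nabla u|^2\le\Lambda$. Then $u\in W^{2,1}(B_1)$ and
\[
 \int_{B_1}|\nabla^2u|\le C(n,\cN,\Lambda).
\]
More generally, $\int_{B_1}|\nabla^ku|^{2/k}\le C(k,n,\cN,\Lambda)$ for all $k\ge1$, where the derivatives are taken on the regular set of $u$.
\end{theorem}

The exponent $2/k$ cannot be raised if $\cN$ contains a harmonic two-sphere. Indeed, if $\omega:\R^2\to\cN$ is harmonic, nonconstant and of finite energy, then $u_\lambda(x)=\omega(x_1/\lambda,x_2/\lambda)$ satisfies $\int_{B_1}|\nabla^ku_\lambda|^p\ge c\lambda^{2-kp}$ for small $\lambda$. Stationarity is used throughout, and we make no claim about weak solutions that violate \eqref{eq:stat}.

The proof also applies to the half-harmonic maps of Da Lio and Rivi\`ere \cite{DLR}, the critical points of
\[
 \int_{\R^{n-1}}|\Delta^{1/4}u|^2,\qquad u\in\cN\ \text{ a.e.}
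\]
As in \cite{MS}, we express stationarity through the harmonic extension. Put $D=\{x_n=0\}$ and $B_r^+=B_r\cap\{x_n>0\}$. We call $u\in W^{1,2}(B_2^+,\R^\ell)$ a \emph{stationary half-harmonic map} if
\begin{itemize}
\item $u$ has values in the convex hull of $\cN$, and $u\in\cN$ a.e.\ on $D$;
\item $\Delta u=0$ in $B_2^+$ and $\partial_nu\perp T_u\cN$ on $D$, in the weak sense;
\item \eqref{eq:stat}, integrated over $B_2^+$, holds for all $X$ that are tangent to $D$ along $D$.
\end{itemize}

\begin{theorem}\label{th:F}
Let $u$ be a stationary half-harmonic map with $\int_{B_2^+}|\nabla u|^2\le\Lambda$. Then $u\in W^{2,1}(B_1^+)$, $u|_D\in W^{1,1}(D\cap B_1)$, and for all $k\ge1$
\[
 \int_{B_1^+}|\nabla^ku|^{2/k}+\int_{D\cap B_1}|\nabla^ku|^{1/k}\,d\cH^{n-1}\le C(k,n,\cN,\Lambda).
\]
\end{theorem}
For global gradient estimates for fractional harmonic maps into spheres, see \cite{HXZ}.

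Part of our argument resembles the scheme that Da Lio and Schikorra \cite{DLS} used for $n/p$-harmonic maps into spheres. They control the part of the derivative orthogonal to the target by the constraint, and the tangential part by the equation. In both cases the error is a three-term commutator, which is quadratic in lower order derivatives. This leads to a decay estimate with a tail, which is then iterated. Here a similar splitting appears at second order, where the commutator is $\Delta(fg)-f\Delta g-g\Delta f=2\nabla f\cdot\nabla g$. It reduces both of our equations to the single inequality $|\Delta w|\lesssim|\nabla w|^2$; see Lemma~\ref{la:split}.

Two features of \cite{DLS} are missing in our setting. The energy is not small, and no antisymmetric test functions are available. The energy may concentrate near an $(n-2)$-plane, around which $u$ could behave like $F\log\dist$. For a sphere, the conservation law forces the flux $F$ to vanish. A nonzero flux would contribute $|F|^2$ to the energy at each scale, but $|F|$ to $\int|\nabla^2u|$. We therefore iterate a quantity which ignores the concentrated energy and still detects $F$.

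Let $n\ge3$, $m=n-2$ and $d\mu=|\nabla u|^2dx$. Set
\[
 \Theta(x,r)=r^{-m}\mu(B_r(x)),\qquad
 \beta(x,r)^2=\min_L\ r^{-n}\int_{B_r(x)}\dist(\cdot,L)^2\,d\mu ,
\]
where $L$ runs over affine $m$-planes. In the half-harmonic case, $u$ denotes the even extension across $D$, and we admit only planes parallel to $D$. The largest scale below $r$ at which the density drops by $\eta$ is
\[
 s_\eta(x,r)=\sup\big(\{0\}\cup\{\rho\in(0,r]:\ \Theta(x,8\rho)-\Theta(x,\rho/8)\ge\eta\}\big).
\]
The main step is the following decay estimate.

\begin{theorem}\label{th:decay}
For every $\Lambda$ there are $\tau,\eta\in(0,10^{-3})$, depending only on $n,\cN,\Lambda$, with the following property. Let $u$ be a stationary harmonic or half-harmonic map, let $B_{20r}(x)\subset B_2$, and let $\Theta(x,20r)\le\Lambda$. If
\begin{equation}\label{eq:nodrop}
 \mu\big(\{p\in B_{2r}(x):\ s_\eta(p,r)>\eta\,\beta(x,r)^2\,r\}\big)\le\eta\,r^m,
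\end{equation}
then $\beta(x,\tau r)\le\frac12\beta(x,r)$.
\end{theorem}

At each point the density can drop by $\eta$ only a bounded number of times. Hence the failure of \eqref{eq:nodrop} produces a summable tail, and we obtain $\sum_j\int\beta(x,\tau^jr_0)^q\,d\mu\le C$ for every $q>0$. The classical estimates correspond to $q=2$. The $W^{2,1}$-estimate needs $q=1$.

Several tools in the proof of Theorem~\ref{th:decay} come from earlier work. The tilt estimate and the harmonic blow-up are modelled on Allard \cite{All72}, and Lemma~\ref{la:allard} is a form of his strong constancy lemma \cite{All86,DDG}. The selection of slices by a maximal function is from \cite{Lin,LinRiv}, and the counting of density drops is from \cite{CN}. Pohozaev identities on necks go back to \cite{SU}; Naber and Valtorta \cite{NV24} use one along an approximating submanifold. The new point is that under \eqref{eq:nodrop} the second moment of $\mu$ about a harmonic graph does not concentrate. This makes the Pohozaev identity accurate to order $o(\beta^2)$, which is enough to exclude the flux.

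\medskip
\emph{Notation.} We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $n,\cN,\Lambda$, and on $k,q$ when these occur. We write $A\approx B$ if $A\lesssim B\lesssim A$. Balls in $\R^m$ and $\R^2$ are denoted by $B^m_r$ and $B^2_r$. Repeated coordinate indices are summed. We refer to the harmonic case as (H) and to the half-harmonic case as (F).

\section{Proof of Theorems \ref{th:H} and \ref{th:F}}
Adding a variable on which $u$ does not depend preserves all hypotheses, with a larger $\Lambda$. By this and a covering argument, we may assume $n\ge3$.

In case (F), the even extension satisfies \eqref{eq:stat} for every $X$. Indeed, the part of $X$ that commutes with the reflection is tangent to $D$, and the remaining part contributes zero by symmetry. So in both cases \eqref{eq:stat} gives the usual monotonicity formula: if $B_R(x)\subset B_2$ and $r<R$, then
\begin{equation}\label{eq:mono}
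 \Theta(x,R)-\Theta(x,r)=2\int_{B_R(x)\setminus B_r(x)}\frac{|(p-x)\cdot\nabla u(p)|^2}{|p-x|^{n}}\,dp .
\end{equation}

We use the $\varepsilon$-regularity theorems of Bethuel \cite{Bet} in case (H) and of Scheven \cite{Sch} in case (F), in the following form.

\begin{quote}
\emph{There is $\varepsilon_0=\varepsilon_0(n,\cN)>0$ such that $\Theta(x,r)\le\varepsilon_0$ implies that $u$ is smooth near $\overline B_{r/2}(x)$. The singular set $\Sigma$ is relatively closed and $\cH^m(\Sigma)=0$.}
\end{quote}

In case (F), ``smooth'' means smooth up to $D$ from either side, and $\Sigma\subset D$. We will decrease $\varepsilon_0$ once, in Lemma~\ref{la:small}. Put $r_0=1/200$, and for $p\in B_1\setminus\Sigma$ let
\[
 r_u(p)=\max\{r\le r_0/2:\ \Theta(p,r)\le\varepsilon_0\}>0 .
\]
Both theorems follow from the next one.

\begin{theorem}\label{th:main2}
For all $k\ge1$ and $q>0$,
\[
 \int_{B_1}\big(r_u^k|\nabla^ku|\big)^q\,r_u^{-2}\lesssim1,\qquad\text{and in case (F) also}\qquad
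 \int_{D\cap B_1}\big(r_u^k|\nabla^ku|\big)^q\,r_u^{-1}\,d\cH^{n-1}\lesssim1 .
\]
\end{theorem}

Indeed, the choices $q=2/k$ and $q=1/k$ give the stated integral bounds. Since $\cH^{n-2}(\Sigma)=0$, almost every line parallel to a coordinate axis misses $\Sigma$, both in $\R^n$ and in $D$. Hence the integrable pointwise derivatives $\nabla^2u$ and $\nabla(u|_D)$ are weak derivatives on the domains named in the theorems.

\subsection*{The tangential and the orthogonal part}
Let $\Phi\in C_c^\infty(\R^\ell,\R^\ell)$ agree near $\cN$ with the nearest point projection. Define
\[
 w=u\quad\text{in case (H)},\qquad
 w=\big(\Phi(u),\ \operatorname{sign}(x_n)\,(u-\Phi(u))\big)\quad\text{in case (F)}.
\]
The second formula is a variant of the reflection used in \cite{Sch}.

\begin{lemma}\label{la:split}
Outside $\Sigma$ the map $w$ is locally $C^{1,1}$, and almost everywhere
\begin{gather*}
 |\Delta w|\lesssim|\nabla u|^2,\qquad |\partial_\xi w|\approx|\partial_\xi u|\quad\text{for all }\xi\in\R^n,\\
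 |\partial_jw\cdot\partial_lw-\partial_ju\cdot\partial_lu|\lesssim\dist(u,\cN)\,|\nabla u|^2 .
\end{gather*}
Let $\xi$ be a unit vector, parallel to $D$ in case (F). Then $f=\partial_\xi w$ is also locally $C^{1,1}$ outside $\Sigma$, and
\begin{equation}\label{eq:lin}
 |\Delta f|\lesssim|\nabla u|^2|f|+|\nabla u||\nabla f| .
\end{equation}
\end{lemma}

\begin{proof}
At a point of $\cN$, the differential $d\Phi$ is the orthogonal projection onto the tangent space. Wherever $u$ is smooth we have the commutator identity
\begin{equation}\label{eq:comm}
 \Delta(\Phi(u))-d\Phi(u)\Delta u=d^2\Phi(u)(\partial_ju,\partial_ju).
\end{equation}

In case (H), the constraint gives $\Phi(u)=u$ and the equation gives $d\Phi(u)\Delta u=0$. So $\Delta w$ equals the right side of \eqref{eq:comm}.

In case (F), $\Delta u=0$ off $D$. There the Laplacian of each component of $w$ equals the right side of \eqref{eq:comm}, up to sign. On $D\setminus\Sigma$, the equation gives $\partial_n\Phi(u)=0$ and the constraint gives $u-\Phi(u)=0$. Hence the even extension of the first component and the odd extension of the second are $C^{1,1}$. The same holds for their derivatives along $D$.

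On each side of $D$, the map $u$ is the sum or the difference of the two components of $w$. This gives $|\partial_\xi w|\approx|\partial_\xi u|$ and $|\nabla\partial_\xi u|\lesssim|\nabla\partial_\xi w|$. Differentiating \eqref{eq:comm} now gives \eqref{eq:lin}. Finally, $V\mapsto(d\Phi\,V,\ V-d\Phi\,V)$ is an isometry at points of $\cN$, which gives the estimate for the inner products.
\end{proof}

\subsection*{Estimates on balls of small energy}

\begin{lemma}\label{la:small}
If $\varepsilon_0$ is small enough and $\Theta(x,r)\le\varepsilon_0$, then for all $k\ge1$
\[
 r^k\sup_{B_{r/8}(x)}|\nabla^ku|\lesssim\beta(x,r)\le\Theta(x,r)^{1/2}.
\]
In particular, $\beta(x,tr)\lesssim t\,\beta(x,r)$ for $t\le1/8$.
\end{lemma}

\begin{proof}
The bound $\beta^2\le\Theta$ follows by taking a plane through $x$. For the first inequality let $x=0$, $r=1$. We use the standard point selection argument, cf.\ \cite{Schoen}.

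Let $p$ maximize $(\frac12-|p|)^{(n+2)/2}|\nabla w(p)|$ on $\overline B_{1/2}$. We may assume that the maximum is positive. Put
\[
 d=\tfrac12(\tfrac12-|p|),\qquad\lambda=|\nabla w(p)|,\qquad t=\min\{d,1/\lambda\}.
\]
On $B_t(p)$ we have $|\nabla w|\lesssim\lambda$ and $|\Delta w|\lesssim\lambda/t$. By the interior $C^{1,1/2}$-estimate, $|\nabla w|\ge\lambda/2$ on $B_{ct}(p)$. Therefore
\[
 \lambda^2t^2\lesssim\Theta(p,t)\le\Theta(p,\tfrac12)\le2^m\varepsilon_0 .
\]
For small $\varepsilon_0$ this forces $t=d$. For every $m$-plane $L$ it follows that
\[
 \int_{B_1}\dist(\cdot,L)^2d\mu\gtrsim\lambda^2\int_{B_{cd}(p)}\dist(\cdot,L)^2\gtrsim\lambda^2d^{n+2}.
\]
By the choice of $p$, this gives $|\nabla u|\lesssim\beta(0,1)\lesssim1$ on $B_{1/4}$.

The higher derivatives are bounded by applying $W^{2,p}$ and Schauder estimates repeatedly to \eqref{eq:comm}. In case (F), the two components of $w$ satisfy homogeneous Neumann and Dirichlet conditions on $D$. The last assertion follows from $\beta(x,tr)^2\le\Theta(x,tr)$.
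\end{proof}

\subsection*{Estimates of the tail}
By \eqref{eq:mono}, $\Theta(x,\rho)\le\Lambda':=2\cdot8^m\Lambda$ for $x\in B_{7/4}$ and $\rho\le1/8$. Let $\tau,\eta$ be given by Theorem~\ref{th:decay} for $\Lambda'$, and put $r_j=\tau^jr_0$.

\begin{lemma}\label{la:tail}
For $p\in B_{7/4}$ and $q>0$ we have $\sum_{j\ge0}\big(s_\eta(p,r_j)/r_j\big)^{q/2}\lesssim1$.
\end{lemma}

\begin{proof}
Let $I$ be the set of $l\ge0$ with $\Theta(p,8r_l)-\Theta(p,r_{l+1}/8)\ge\eta$. No radius lies in more than three of the intervals $(r_{l+1}/8,8r_l)$. By monotonicity, $\#I\le3\Lambda'/\eta$.

Every $\rho$ in the definition of $s_\eta(p,r_j)$ lies in $(r_{l+1},r_l]$ for some $l\in I$ with $l\ge j$. Hence the sum is at most $\sum_{l\in I}\sum_{j\le l}\tau^{(l-j)q/2}\lesssim1$.
\end{proof}

\begin{proposition}\label{pr:sum}
For every $q>0$ we have $\displaystyle\sum_{j\ge0}\int_{B_{3/2}}\beta(x,r_j)^q\,d\mu(x)\lesssim1$.
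\end{proposition}

\begin{proof}
We claim that for $x\in B_{3/2}$
\begin{equation}\label{eq:iter}
 \beta(x,r_{j+1})^q\le2^{-q}\beta(x,r_j)^q+C\,r_j^{-m}\int_{B_{2r_j}(x)}\Big(\frac{s_\eta(p,r_j)}{r_j}\Big)^{q/2}d\mu(p).
\end{equation}
If \eqref{eq:nodrop} holds with $r=r_j$, this is Theorem~\ref{th:decay}. If it fails, the last term is at least $C\eta^{1+q/2}\beta(x,r_j)^q$, and we use the trivial bound $\beta(x,r_{j+1})\le\tau^{-n/2}\beta(x,r_j)$.

Let $a_j$ be the $j$-th integral in the statement. Integrate \eqref{eq:iter} against $\mu$, and use Fubini's theorem and $\mu(B_{2r_j}(p))\lesssim r_j^m$. This gives
\[
 a_{j+1}\le2^{-q}a_j+C\int_{B_{7/4}}\big(s_\eta(p,r_j)/r_j\big)^{q/2}d\mu(p).
\]
Since $a_0\lesssim1$, summation in $j$ and Lemma~\ref{la:tail} finish the proof.
\end{proof}

\subsection*{Putting the estimates together}

\begin{proof}[Proof of Theorem~\ref{th:main2}]
Let $p\in B_1\setminus\Sigma$ and $r=r_u(p)$. If $r=r_0/2$, both integrands are bounded at $p$ by Lemma~\ref{la:small}.

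Otherwise $\mu(B_r(p))=\varepsilon_0r^m$. Choose $j$ with $r_{j+1}<2r\le r_j$. For $x\in B_r(p)$ we have $B_r(p)\subset B_{r_j}(x)$, and hence $\beta(p,r)\lesssim\beta(x,r_j)$. Average the $q$-th power of this inequality over $B_r(p)$ with respect to $\mu$, and apply Lemma~\ref{la:small}. For $b\in\{1,2\}$ we obtain
\[
 \big(r^k|\nabla^ku(p)|\big)^q\,r^{-b}\lesssim\sum_{j\ge0}r_j^{-m-b}\int_{B_{r_j}(p)}\beta(x,r_j)^q\,d\mu(x).
\]
Integrate in $p$ over $B_1$ if $b=2$, and over $D\cap B_1$ if $b=1$. These sets have dimension $m+b$, so Fubini's theorem and Proposition~\ref{pr:sum} give the result.
\end{proof}

\begin{remark}
{\rm Theorem~\ref{th:main2} also bounds the energy of neck regions at a definite rate. For $0<q<2$ and $\delta>0$, the set $\{r_u|\nabla u|\le\delta\}\cap B_1$ carries energy at most $C\delta^{2-q}$.}
\end{remark}

\appendix
\section{Decay of the Excess: Proof of Theorem \ref{th:decay}}
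The number $\tau$ will be fixed at the end, and no implicit constant below depends on it. Suppose that no $\eta$ works for this $\tau$. After translating and scaling, we find $\eta_i\to0$ and maps $u_i$ on $B_{20}$ which satisfy the hypotheses with $x=0$, $r=1$, $\eta=\eta_i$, while
\begin{equation}\label{eq:contra}
 \beta_{u_i}(0,\tau)>\tfrac12\beta_i,\qquad\beta_i:=\beta_{u_i}(0,1).
\end{equation}
In particular $\beta_i>0$. In case (F), the hyperplane has become $D_i=\{x_n=d_i\}$. We pass to subsequences without comment. By \eqref{eq:mono}, $\Theta_{u_i}(p,\rho)\lesssim1$ for $p\in B_{10}$ and $\rho\le10$.

If $\Theta_{u_i}(0,\frac1{100})\le\varepsilon_0$, Lemma~\ref{la:small} gives $\beta_{u_i}(0,\tau)\lesssim\tau\beta_i$. This contradicts \eqref{eq:contra} for small $\tau$. So we may assume
\begin{equation}\label{eq:mass}
 \Theta_{u_i}(0,\tfrac1{100})>\varepsilon_0\qquad\text{for all }i.
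\end{equation}

\subsection{The limit plane}
Let $\mu_i=|\nabla u_i|^2dx\rightharpoonup\mu_\infty$, and let $S=B_2\cap\supp\mu_\infty$. By \eqref{eq:mass}, $S$ meets $\overline B_{1/100}$.

Let $p\in S$. By \eqref{eq:nodrop} there are points $p_i\to p$ with $s_{\eta_i}(p_i,1)\to0$. So for each fixed $\rho\in(0,1]$,
\[
 \Theta_{u_i}(p_i,8\rho)-\Theta_{u_i}(p_i,\rho/8)\to0 .
\]
It follows that $\rho^{-m}\mu_\infty(B_\rho(p))$ is a positive constant for $0<\rho<8$. By \eqref{eq:mono} and the bound on $\Theta_{u_i}$, it also follows that
\[
 \int_{B_4}|(x-p)\cdot\nabla u_i|^2\,dx\to0 .
\]
Let $V$ be the affine hull of $S$. Subtracting the last relation for different $p$, we see that $\partial_\xi u_i\to0$ in $L^2(B_4)$ for every $\xi$ parallel to $V$. Then \eqref{eq:stat} with $X=\varphi\xi$ gives $\partial_\xi\mu_\infty=0$ in $B_4$. Thus in $B_2$ the measure $\mu_\infty$ is a constant multiple of Lebesgue measure on $V$. Its growth rate forces $\dim V=m$. Using \eqref{eq:mass}, we get
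\[
 \mu_\infty=\theta\,\cH^m|_V\quad\text{in }B_2,\qquad\theta\approx1 .
\]

In case (F), the $u_i$ are harmonic off $D_i$, so $\nabla u_i$ is uniformly bounded at any fixed distance from $D_i$. Hence the $D_i$ converge to a hyperplane containing $V$, and $V$ is an admissible plane.

In both cases we conclude that $\beta_i\to0$, and that planes $L_i$ realizing $\beta_i$ converge to $V$. Apply rigid motions which send $L_i$ to $L=\R^m\times\{0\}$, and send the point of $L_i$ nearest to $0$ to the origin. In case (F) we choose them to preserve the $x_n$-direction. Write
\[
 x=(z,y)\in\R^m\times\R^2,\qquad Q_a=B^m_a\times B^2_a .
\]
Indices $\alpha,\gamma$ refer to $z$, and indices $a,b$ on derivatives and components refer to $y$. The old centre has become a point $x_i\in\{z=0\}$ with $\limsup|x_i|\le\frac1{100}$. We have
\begin{equation}\label{eq:height}
 \int_{Q_{1/2}}|y|^2d\mu_i\le\beta_i^2,\qquad\mu_i\rightharpoonup\theta\,\cH^m|_L\quad\text{in }Q_{1/2}.
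\end{equation}
In case (F), now $D_i=\{y_2=d_i\}$ with $d_i\to0$.

We will use one form of \eqref{eq:stat} three times. Let $\varphi(z)$ and $\chi(y)$ be cutoff functions, let $g(z)\in\R^2$ be smooth, and put $Y=y-g(z)$. The field $X=(0,\varphi\chi Y)$ gives
\begin{equation}\label{eq:poho}
\begin{split}
 0={}&2\int\varphi\chi\,\big(|\nabla_zu|^2+\partial_\alpha g^a\,\partial_\alpha u\cdot\partial_au\big)
 -2\int\chi\,\partial_\alpha\varphi\;Y^a\,\partial_\alpha u\cdot\partial_au\\
 &+\int\varphi\,\big(|\nabla u|^2\,Y\cdot\nabla\chi-2\,Y^a\partial_b\chi\ \partial_au\cdot\partial_bu\big).
\end{split}
\end{equation}

First take $g=0$ and $\varphi=\varphi_0^2$, where $\varphi_0\chi$ is supported in $Q_{1/2}$ and equals $1$ on $Q_{2/5}$. The last integral is $O(\beta_i^2)$ by \eqref{eq:height}. Young's inequality in the second integral then yields the tilt estimate
\begin{equation}\label{eq:tilt}
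 \int_{Q_{2/5}}|\nabla_zu_i|^2\lesssim\beta_i^2 .
\end{equation}

On compact subsets of $Q_{1/2}\setminus L$, Lemma~\ref{la:small} and \eqref{eq:height} give $|\nabla u_i|=O(\beta_i)$. Hence $|\Delta w_i|=O(\beta_i^2)$ there. Since $Q_{1/2}\setminus L$ is connected, there are constants $c_i$ and a harmonic function $v$ with
\[
 (w_i-c_i)/\beta_i\to v\quad\text{in }C^1_{\rm loc}(Q_{1/2}\setminus L).
\]
Moreover $\dist(u_i,\cN)\to0$ locally uniformly on this set. In case (F) this holds because $u_i\in\cN$ on $D_i$. By Lemma~\ref{la:split}, \eqref{eq:height} and \eqref{eq:tilt},
\begin{gather}
 \beta_i^{-2}\,\partial_ju_i\cdot\partial_lu_i\to\partial_jv\cdot\partial_lv\quad\text{in }L^\infty_{\rm loc}(Q_{1/2}\setminus L),\label{eq:conv}\\
 \int_{Q_{2/5}}|y|^2|\nabla v|^2+|\nabla_zv|^2\lesssim1 .\label{eq:v}
\end{gather}
These bounds still allow $v$ to have a logarithmic singularity along $L$.

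\subsection{Moments of the energy on slices}
Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,\frac12]$, $\zeta=0$ on $[2,\infty)$, and $\zeta'<0$ on $[\frac34,\frac32]$. Put $\zeta_t(y)=\zeta(|y|/t)$ and $\chi_0=\zeta_{1/100}$. For a polynomial $P$ on $\R^2$ of degree at most two, define
\[
 M_i^P(z)=\int P(y/\beta_i)\,\chi_0(y)\,|\nabla u_i(z,y)|^2\,dy .
\]

\begin{lemma}\label{la:mom}
Along a subsequence, every $M_i^P$ converges in $L^1_{\rm loc}(B^m_{1/3})$. We have $M_i^1\to\theta$ and $M_i^{y_a}\to\theta h^a$, where $h:B^m_{1/3}\to\R^2$ is harmonic and $\|h\|_{L^2}\lesssim1$. In case (F), the component $h^2$ is constant. For $\varphi\in C_c^\infty(B^m_{1/3})$ and $0<t\le\frac1{100}$,
\begin{equation}\label{eq:limits}
 \frac1{\beta_i}\int\varphi\zeta_t\,\partial_\alpha u_i\cdot\partial_au_i\to-\frac\theta2\int\varphi\,\partial_\alpha h^a\,dz,\qquad
 \int\varphi\zeta_t\,\partial_au_i\cdot\partial_bu_i\to\frac\theta2\,\delta_{ab}\int\varphi\,dz .
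\end{equation}
\end{lemma}

\begin{proof}
Write $P_i(y)=P(y/\beta_i)\chi_0(y)$. With constants depending on $P$,
\[
 |P_i|\lesssim1+|y|^2/\beta_i^2,\qquad|\nabla P_i|\lesssim\beta_i^{-1}(1+|y|/\beta_i).
\]
Testing \eqref{eq:stat} with $X=(P_i(y)Z(z),0)$ gives
\begin{equation}\label{eq:mom}
 \int M_i^P\dv Z=2\int A_i^{\alpha\gamma}\,\partial_\alpha Z^\gamma+2\int b_i^\gamma Z^\gamma,
\end{equation}
where
\[
 A_i^{\alpha\gamma}=\int P_i\ \partial_\alpha u_i\cdot\partial_\gamma u_i\,dy,\qquad
 b_i^\gamma=\int\partial_aP_i\ \partial_au_i\cdot\partial_\gamma u_i\,dy .
\]
By \eqref{eq:height}, \eqref{eq:tilt} and the Cauchy--Schwarz inequality, $M_i^P$ and $b_i$ are bounded in $L^1(B^m_{1/3})$.

By \eqref{eq:tilt}, the region $|y|<t$ contributes $O(\beta_i^2+t^2)$ to $\|A_i\|_{L^1}$. Together with \eqref{eq:conv}, this shows that $A_i\to A$ in $L^1(B^m_{1/3})$. Here
\[
 A^{\alpha\gamma}=\int P^{(2)}\chi_0\ \partial_\alpha v\cdot\partial_\gamma v\,dy,
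\]
and $P^{(2)}$ is the quadratic part of $P$. Apply Caccioppoli's inequality to the harmonic function $\nabla_zv$ on balls of radius comparable to $|y|$. With \eqref{eq:v} this gives $\int_{Q_{1/3}}|y|^2|\nabla\nabla_zv|^2\lesssim1$. Hence $A\in W^{1,1}(B^m_{1/3})$.

We may therefore replace $(A_i,b_i)$ in \eqref{eq:mom} by $(A_i-A,\ b_i-\dv A)$. If $P\ge0$, Lemma~\ref{la:allard} shows that $M_i^P$ is precompact in $L^1_{\rm loc}$. Nonnegative polynomials span the finite-dimensional space of all $P$, so the first assertion follows.

By \eqref{eq:height}, $M_i^1\to\theta$. Define $h$ by $M_i^{y_a}\to\theta h^a$. The inequality $|M_i^{y_a}|^2\le M_i^1M_i^{|y|^2}$ gives $\|h\|_{L^2}\lesssim1$.

Any region at a fixed distance from $L$ has energy $O(\beta_i^2)$. So it suffices to prove \eqref{eq:limits} with $\chi_0$ in place of $\zeta_t$, and the terms containing $\nabla\chi_0$ may be discarded. The first limit, with $\partial_\alpha h^a$ understood as a distribution, is then \eqref{eq:mom} for $P=y_a$.

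Let $\mathbf e_1,\mathbf e_2$ be the standard basis of $\R^2$. The fields $X=(0,\varphi\chi_0\mathbf e_a)$ and $X=(0,\varphi\chi_0y_a\mathbf e_b)$ give
\[
 \int\chi_0\,\partial_\alpha\varphi\ \partial_\alpha u_i\cdot\partial_au_i=O(\beta_i^2),\qquad
 \int\varphi\chi_0\big(\delta_{ab}|\nabla u_i|^2-2\,\partial_au_i\cdot\partial_bu_i\big)=O(\beta_i^2).
\]
The first relation shows that $\Delta h=0$. The second is the remaining limit in \eqref{eq:limits}.

In case (F), $|\nabla u_i|$ is even about $y_2=d_i$. Thus $\int(y_2-d_i)\,\chi_0(y-d_i\mathbf e_2)\,|\nabla u_i|^2dy=0$. The function $\chi_0-\chi_0(\cdot-d_i\mathbf e_2)$ is supported at a fixed distance from $L$, so
\[
 M_i^{y_2}-(d_i/\beta_i)\,M_i^1\to0\quad\text{in }L^1 .
\]
Hence $d_i/\beta_i$ converges, and $h^2$ equals its limit.
\end{proof}

\subsection{Local estimates on a neck}
We next show that on a good slice, almost all of the energy lies very close to one point.

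\begin{lemma}\label{la:neck}
Let $K\ge1$, and let $i$ be large depending on $K$. Suppose that $p=(z_0,y_0)$ satisfies $|z_0|<\frac14$, $|y_0|\le K\beta_i$, $s_{\eta_i}(p,1)<\beta_i^2$, and
\begin{equation}\label{eq:max}
 \rho^{-m}\int_{B^m_\rho(z_0)\times B^2_{2/5}}|\nabla_zu_i|^2\le K^2\beta_i^2\qquad\text{for all }\rho\le\tfrac1{10}.
\end{equation}
Then, with a constant independent of $K$,
\[
 |\nabla u_i(z_0,y)|\lesssim K\beta_i\,|y-y_0|^{-3/2}\qquad\text{for }\beta_i^2\le|y-y_0|\le\tfrac1{20}.
\]
\end{lemma}

\begin{proof}
We drop the index $i$ and translate $p$ to the origin.

\emph{Step 1: the neck has small energy at each scale.} Let $\beta^2\le\rho\le\frac1{20}$. Use \eqref{eq:poho} with $g=0$, $\chi=\zeta_\rho$ and $\varphi=\zeta(|z|/\rho)$. Write $\partial_{|y|}$ for the radial derivative in $y$. By \eqref{eq:max} and the bound on $\Theta$,
\[
 \int\varphi\,|y||\nabla\zeta_\rho|\,\big(|\nabla u|^2-2|\partial_{|y|}u|^2\big)\lesssim(K^2\beta^2+K\beta)\,\rho^m .
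\]
On the support of this integrand, $\rho/2\le|y|\le|x|\le3\rho$ and
\[
 |y||\partial_{|y|}u|\le|x\cdot\nabla u|+|z||\nabla_zu| .
\]
Since $\rho>s_\eta(0,1)$, \eqref{eq:mono} and \eqref{eq:max} bound the integral of $|\partial_{|y|}u|^2$ over this support by $C(\eta+K^2\beta^2)\rho^m$. Therefore
\[
 \Theta\big((0,y),\rho/4\big)\lesssim\delta^2:=\eta+K\beta\qquad\text{for }|y|=\rho,
\]
and $\delta\to0$ as $i\to\infty$. Lemma~\ref{la:small} gives $|\nabla u|\lesssim\delta/\rho$ on $B_{\rho/32}(0,y)$.

On this ball, \eqref{eq:lin} shows that $f=\partial_\alpha w$ satisfies $|\Delta f|\lesssim\rho^{-2}|f|+\rho^{-1}|\nabla f|$. Interior estimates for this linear inequality, together with \eqref{eq:max}, yield
\begin{equation}\label{eq:zder}
 |y|\,|\nabla_zw(0,y)|+|y|^2\,|\nabla\nabla_zw(0,y)|\lesssim K\beta .
\end{equation}

\emph{Step 2: a weighted estimate on the slice.} Identify $\R^2$ with $\mathbb C$. On the annulus $\beta^2\le|y|\le\frac1{20}$ define the Lipschitz function $G(y)=y\,\partial w(0,y)$, where $\partial$ is the complex derivative in $y$. Then $|G|=\frac12|y||\nabla_yw|$ and $\bar\partial G=\frac14\,y\,(\Delta w-\Delta_zw)$. By Step 1 and Lemma~\ref{la:split},
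\[
 |G|\lesssim\delta,\qquad|\bar\partial G|\lesssim(\delta|G|+K\beta)/|y| .
\]
By \eqref{eq:height} and Lemma~\ref{la:small}, we also have $|G|\lesssim\beta$ for $|y|\ge\frac1{40}$.

Let $H=\sup|y|^{1/2}|G|<\infty$. Choose a standard cutoff function $\psi$, supported in the annulus, with $\psi=1$ for $2\beta^2\le|y|\le\frac1{40}$ and $|\nabla\psi|\lesssim1/|y|$. On the two remaining parts of the annulus, $|y|^{1/2}|G|\lesssim\beta$. Hence
\[
 |\bar\partial(\psi G)|\lesssim(\delta H+K\beta)\,|y|^{-3/2}.
\]
Now use the Cauchy formula and the identity $\int_{\R^2}|y'|^{-3/2}|y-y'|^{-1}dy'=c|y|^{-1/2}$. They give $H\lesssim\delta H+K\beta$. For large $i$ we conclude that $H\lesssim K\beta$. With \eqref{eq:zder}, this proves the lemma.
\end{proof}

\begin{proposition}[No concentration of the second moment]\label{pr:noconc}
We have
\[
 \lim_{t\to0}\ \limsup_{i\to\infty}\ \beta_i^{-2}\int_{B^m_{1/4}\times B^2_t}|y-\beta_ih(z)|^2\,d\mu_i=0 .
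\]
\end{proposition}

\begin{proof}
Fix $K\ge1$ and let
\[
 E_i=\{(z,y)\in Q_{1/2}:\ |y|>K\beta_i\ \text{ or }\ s_{\eta_i}((z,y),1)\ge\beta_i^2\}.
\]
By \eqref{eq:height} and \eqref{eq:nodrop}, $\mu_i(E_i)\le K^{-2}+\eta_i$. Let $Z_i$ be the set of $z\in B^m_{1/4}$ which satisfy \eqref{eq:max} with $z_0=z$, and also
\[
 \int\mathbf 1_{E_i}(z,y)|\nabla u_i|^2dy<\frac\theta2,\qquad
 |M_i^1(z)-\theta|+\sum_a|M_i^{y_a}(z)-\theta h^a(z)|\le\kappa_i .
\]
Here $\kappa_i\to0$ so slowly that the last condition fails only on a set of measure $o(1)$. This is possible by Lemma~\ref{la:mom}. The weak type bound for the maximal function, \eqref{eq:tilt}, and Chebyshev's inequality give
\begin{equation}\label{eq:badslices}
 \limsup_{i\to\infty}|B^m_{1/4}\setminus Z_i|\lesssim K^{-2}.
\end{equation}

Let $z\in Z_i$ with $i$ large. Since $M_i^1(z)>\theta/2$, there is $y_0$ with $(z,y_0)\in Q_{1/2}\setminus E_i$. Lemma~\ref{la:neck} applies at this point. Split the slice at $|y-y_0|=\beta_i^2$. For fixed $t<\frac1{200}$ and large $i$ we get
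\begin{align*}
 \int|y-y_0|\,\chi_0\,|\nabla u_i|^2dy&\lesssim K^2\beta_i^2\,|\log\beta_i|,\\
 \int_{|y|<t}|y-y_0|^2\,|\nabla u_i|^2dy&\lesssim\beta_i^4+K^2\beta_i^2\,t .
\end{align*}
The first bound shows that $M_i^{y_a}(z)-(y_0^a/\beta_i)M_i^1(z)\to0$. Hence $|y_0-\beta_ih(z)|=o(\beta_i)$, uniformly for $z\in Z_i$. By the second bound, the slices over $Z_i$ contribute at most $CK^2t$ to the upper limit in the statement.

On any slice, the normalized integral is at most $2M_i^{|y|^2}+2|h|^2M_i^1$. By Lemma~\ref{la:mom}, these functions are uniformly integrable on $B^m_{1/4}$. In view of \eqref{eq:badslices}, the contribution of the remaining slices tends to zero as $K\to\infty$, uniformly in $t$. Let first $t\to0$ and then $K\to\infty$.
\end{proof}

\subsection{The flux vanishes}

\begin{proposition}\label{pr:flux}
The function $v$ extends harmonically to $Q_{1/5}$, and $\sup_{Q_{1/10}}|\nabla v|\lesssim1$.
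\end{proposition}

\begin{proof}
\emph{Step 1: the Pohozaev inequality.} Take $0\le\varphi\in C_c^\infty(B^m_{1/4})$ with $\varphi=1$ on $B^m_{1/5}$. Use \eqref{eq:poho} for $u_i$ with $\chi=\zeta_t$ and $g=\beta_ih$, and divide by $\beta_i^2$. We treat the three integrals in turn.

Expanding $\sum_\alpha|\partial_\alpha u_i+\partial_\alpha g^a\partial_au_i|^2\ge0$ gives
\[
 |\nabla_zu_i|^2+\partial_\alpha g^a\,\partial_\alpha u_i\cdot\partial_au_i
 \ \ge\ -\beta_i\,\partial_\alpha h^a\ \partial_\alpha u_i\cdot\partial_au_i
 -\beta_i^2\,\partial_\alpha h^a\partial_\alpha h^b\ \partial_au_i\cdot\partial_bu_i .
\]
Integrate against $\beta_i^{-2}\varphi\zeta_t$. By \eqref{eq:limits}, the right side tends to
\[
 \frac\theta2\int\varphi|\nabla h|^2-\frac\theta2\int\varphi|\nabla h|^2=0 .
\]
So the first integral in \eqref{eq:poho} has nonnegative lower limit.

By \eqref{eq:tilt}, the Cauchy--Schwarz inequality and Proposition~\ref{pr:noconc}, the second integral tends to zero when $i\to\infty$ and then $t\to0$. The third integral is supported away from $L$, and converges by \eqref{eq:conv}. Since $y\cdot\nabla\zeta_t=-|y||\nabla\zeta_t|$, we arrive at
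\begin{equation}\label{eq:pv}
 \limsup_{t\to0}\int\varphi\,|y||\nabla\zeta_t|\,\big(2|\partial_{|y|}v|^2-|\nabla v|^2\big)\le0 .
\end{equation}

\emph{Step 2: the angular derivative.} Let $f=y_1\partial_{y_2}v-y_2\partial_{y_1}v$. This function is harmonic off $L$, lies in $L^2(Q_{2/5})$ by \eqref{eq:v}, and has mean zero on each circle around $L$.

Given $\psi\in C_c^\infty(Q_{2/5})$, let $\psi'$ be $\psi$ minus its average over rotations in $y$. Then $|\psi'|=O(|y|)$, so $\Delta(\zeta_t\psi')$ is bounded in $L^2$. It is supported in $\{|y|\le2t\}$. Consequently
\[
 \int f\,\Delta\psi=\int f\,\Delta\psi'=\int f\,\Delta(\zeta_t\psi')\to0\qquad\text{as }t\to0 .
\]
Thus $f$ is harmonic across $L$. Its circular means vanish, so $f=0$ on $L$ and $f/|y|$ is locally bounded.

\emph{Step 3: removal of the singularity.} We have
\[
 2|\partial_{|y|}v|^2-|\nabla v|^2=|\nabla v|^2-2|\nabla_zv|^2-2|f|^2/|y|^2 .
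\]
The last two terms are integrable near $L$, so they do not contribute to the limit in \eqref{eq:pv}. Therefore
\[
 \int_{B^m_{1/5}\times\{3t/4<|y|<3t/2\}}|\nabla v|^2\to0\qquad\text{as }t\to0 .
\]
Summing over dyadic annuli gives $\int_{B^m_{1/5}\times B^2_t}|\nabla v|=o(t)$. Since $L$ has codimension two, $v\in W^{1,1}(Q_{1/5})$. For $\psi\in C_c^\infty(Q_{1/5})$,
\[
 \int\nabla v\cdot\nabla\psi=\int\nabla v\cdot\nabla(\zeta_t\psi)\to0 .
\]
So $v$ is harmonic in $Q_{1/5}$. Finally, the local maximum estimate with exponent $\frac12$, H\"older's inequality and \eqref{eq:v} give
\[
 \sup_{Q_{1/10}}|\nabla v|^{1/2}\lesssim\int_{Q_{1/5}}|\nabla v|^{1/2}
 \le\Big(\int_{Q_{1/5}}|y|^2|\nabla v|^2\Big)^{1/4}\Big(\int_{Q_{1/5}}|y|^{-2/3}\Big)^{3/4}\lesssim1 .\qedhere
\]
\end{proof}

\subsection{Conclusion}
In the present coordinates, \eqref{eq:contra} reads $\beta_{u_i}(x_i,\tau)>\beta_i/2$. Let $x_i\to x_\infty\in\{z=0\}$.

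If $|x_\infty|>2\tau$, the balls $B_\tau(x_i)$ stay away from $L$. By \eqref{eq:conv} and Proposition~\ref{pr:flux}, for large $i$
\[
 \beta_{u_i}(x_i,\tau)^2\le\Theta_{u_i}(x_i,\tau)\lesssim\tau^2\beta_i^2 .
\]

If $|x_\infty|\le2\tau$, we use the planes
\[
 L_i'=\{y=\beta_i(h(0)+\nabla h(0)z)\}.
\]
They are admissible in case (F) because $h^2$ is constant. Since $h$ is harmonic with $\|h\|_{L^2}\lesssim1$, on $B_\tau(x_i)$ we have
\[
 \dist(x,L_i')\le|y-\beta_ih(z)|+C\beta_i\tau^2 .
\]
Apply Proposition~\ref{pr:noconc} near $L$, and \eqref{eq:conv} away from $L$. With Proposition~\ref{pr:flux} we get
\[
 \limsup_{i\to\infty}\ \beta_i^{-2}\int_{B_\tau(x_i)}\dist(\cdot,L_i')^2\,d\mu_i
 \lesssim\int_{B_{4\tau}}|y|^2|\nabla v|^2+\tau^{m+4}\lesssim\tau^{n+2}.
\]

In both cases $\beta_{u_i}(x_i,\tau)\le C_0\tau\beta_i$ for large $i$, where $C_0=C_0(n,\cN,\Lambda)$. If $\tau$ was chosen with $C_0\tau<\frac12$, this contradicts \eqref{eq:contra}. Theorem~\ref{th:decay} is proved. \qed

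\section{Compactness in $L^1$}
Lemma~\ref{la:mom} relied on the following fact, which is essentially due to Allard \cite{All86}; see also \cite{DDG}. We include the proof.

\begin{lemma}\label{la:allard}
Let $B\subset\R^m$ be a ball. Let $M_i\ge0$ and $b_i$ be bounded in $L^1(B)$, and let $A_i\to0$ in $L^1(B)$. Suppose that
\[
 \int M_i\dv Z=\int A_i^{\alpha\gamma}\partial_\alpha Z^\gamma+\int b_i\cdot Z\qquad\text{for all }Z\in C_c^\infty(B,\R^m).
\]
Then $(M_i)$ is precompact in $L^1_{\rm loc}(B)$.
\end{lemma}

\begin{proof}
Multiply $M_i$ and $A_i$ by a nonnegative cutoff function. The identity persists with a new $b_i$, which is still bounded in $L^1$. So we may assume that all functions are supported in a fixed compact set and that the identity holds on $\R^m$.

Let $\Gamma$ be the fundamental solution of $\Delta$. Then
\[
 M_i=R_i+f_i,\qquad R_i=\partial_\alpha\partial_\gamma(\Gamma*A_i^{\alpha\gamma}),\qquad f_i=-\partial_\gamma\Gamma*b_i^\gamma .
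\]
Since $\nabla\Gamma\in L^1_{\rm loc}$, the sequence $(f_i)$ is precompact in $L^1_{\rm loc}$ by the Kolmogorov--Riesz criterion. In particular $R_i\in L^1_{\rm loc}$.

Clearly $R_i\to0$ as distributions. Apply the Calder\'on--Zygmund weak type estimate to mollifications of $A_i$ and pass to the limit. This gives $|\{|R_i|>\lambda\}|\lesssim\|A_i\|_{L^1}/\lambda$, so $R_i\to0$ in measure.

As $M_i\ge0$, the negative part satisfies $R_i^-\le|f_i|$. By Vitali's theorem, $R_i^-\to0$ in $L^1_{\rm loc}$. For every test function $\varphi\ge0$ it follows that
\[
 \int\varphi|R_i|=\int\varphi R_i+2\int\varphi R_i^-\to0 .\qedhere
\]
\end{proof}

\begin{thebibliography}{CLMS93}

\bibitem[All72]{All72}
W.~K. Allard. On the first variation of a varifold. {\em Ann. of Math. (2)}, 95:417--491, 1972.

\bibitem[All86]{All86}
W.~K. Allard. An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled. {\em Proc. Sympos. Pure Math.}, 44:1--28, 1986.

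\bibitem[Bet93]{Bet}
F.~Bethuel. On the singular set of stationary harmonic maps. {\em Manuscripta Math.}, 78:417--443, 1993.

\bibitem[CLMS93]{CLMS}
R.~Coifman, P.-L. Lions, Y.~Meyer, and S.~Semmes. Compensated compactness and Hardy spaces. {\em J. Math. Pures Appl.}, 72:247--286, 1993.

\bibitem[CN13]{CN}
J.~Cheeger and A.~Naber. Quantitative stratification and the regularity of harmonic maps and minimal currents. {\em Comm. Pure Appl. Math.}, 66:965--990, 2013.

\bibitem[DDG18]{DDG}
G.~De~Philippis, A.~De~Rosa, and F.~Ghiraldin. Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies. {\em Comm. Pure Appl. Math.}, 71:1123--1148, 2018.

\bibitem[DLR11]{DLR}
F.~Da~Lio and T.~Rivi\`ere. Three-term commutator estimates and the regularity of $1/2$-harmonic maps into spheres. {\em Anal. PDE}, 4:149--190, 2011.

\bibitem[DLS14]{DLS}
F.~Da~Lio and A.~Schikorra. $n/p$-harmonic maps: regularity for the sphere case. {\em Adv. Calc. Var.}, 7:1--26, 2014.

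\bibitem[H\'el02]{Hel}
F.~H\'elein. {\em Harmonic Maps, Conservation Laws and Moving Frames}. Cambridge University Press, second edition, 2002.

\bibitem[HXZ26]{HXZ}
Y.~He, C.-L. Xiang, and G.-F. Zheng. Optimal first order global regularity for fractional harmonic maps into spheres. {\em Preprint, arXiv:2611.19817}, 2026.

\bibitem[Lin99]{Lin}
F.-H. Lin. Gradient estimates and blow-up analysis for stationary harmonic maps. {\em Ann. of Math. (2)}, 149:785--829, 1999.

\bibitem[LR02]{LinRiv}
F.-H. Lin and T.~Rivi\`ere. Energy quantization for harmonic maps. {\em Duke Math. J.}, 111:177--193, 2002.

\bibitem[LR14]{LauRiv}
P.~Laurain and T.~Rivi\`ere. Angular energy quantization for linear elliptic systems with antisymmetric potentials and applications. {\em Anal. PDE}, 7:1--41, 2014.

\bibitem[LS16]{LS}
T.~Lamm and B.~Sharp. Global estimates and energy identities for elliptic systems with antisymmetric potentials. {\em Comm. Partial Differential Equations}, 41:579--608, 2016.

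\bibitem[MS15]{MS}
V.~Millot and Y.~Sire. On a fractional Ginzburg--Landau equation and $1/2$-harmonic maps into spheres. {\em Arch. Ration. Mech. Anal.}, 215:125--210, 2015.

\bibitem[NV17]{NV17}
A.~Naber and D.~Valtorta. Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps. {\em Ann. of Math. (2)}, 185:131--227, 2017.

\bibitem[NV24]{NV24}
A.~Naber and D.~Valtorta. Energy identity for stationary harmonic maps. {\em arXiv:2401.02242}, 2024.

\bibitem[Riv07]{Riv}
T.~Rivi\`ere. Conservation laws for conformally invariant variational problems. {\em Invent. Math.}, 168:1--22, 2007.

\bibitem[Sch84]{Schoen}
R.~Schoen. Analytic aspects of the harmonic map problem. In {\em Seminar on Nonlinear Partial Differential Equations}, pages 321--358. Springer, 1984.

\bibitem[Sch06]{Sch}
C.~Scheven. Partial regularity for stationary harmonic maps at a free boundary. {\em Math. Z.}, 253:135--157, 2006.

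\bibitem[SU81]{SU}
J.~Sacks and K.~Uhlenbeck. The existence of minimal immersions of $2$-spheres. {\em Ann. of Math. (2)}, 113:1--24, 1981.

\end{thebibliography}
\end{document}
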